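\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\hQ}{\widehat{Q}}
\newcommand{\om}{\omega}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Simple Lie algebras with a polynomial identity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}\label{sintro}

The structure theory of algebras with polynomial identities began with
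Kaplansky's theorem \cite{Ka}, by which a simple unital associative algebra
satisfying an identity is finite dimensional over its center. For Lie
algebras the literal analogue is false. Vector fields on the line form a
simple Lie algebra which satisfies the \emph{standard identity}
\begin{equation}\label{stand}
\sum_{\sigma}\sgn(\sigma)\,
[x_{\sigma(1)},[x_{\sigma(2)},\dots,[x_{\sigma(n)},x_0]\dots]]=0
\end{equation}
with $n=4$. For larger $n$, this identity holds in the Lie algebra $W_N$ of
formal vector fields in $N$ variables. Hence it holds in the special,
Hamiltonian and contact algebras $S_N$, $H_N$, $K_N$, and in every Lie
algebra that embeds in one of these after an extension of scalars. It is a
long-standing question whether there are simple Lie algebras with an identity
that do not come from vector fields in this way (see \cite{Ba, R4} for
background).

The purpose of this paper is to prove that in characteristic $0$ there are
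none. To describe the approach, consider the following tensor, built from
polynomial vector fields on the line:
\begin{equation}\label{locw}
\om=\sum_{i=0}^M(-1)^i\binom Mi\,t^{M-i}\partial_t\otimes t^i\partial_t ,
\qquad M\text{ even}.
\end{equation}
As a function of two points, $\om$ is $(z-w)^M$. A Lie monomial in $a$, $b$
and $j$ further arguments is a bidifferential operator of order at most $j+1$
in $(a,b)$, so it kills $\om$ when $M>j+1$. This expresses the locality of
the bracket. On the other hand, $\om$ is a quadratic function on the dual
space. For $M>0$ it vanishes, together with all its images under the adjoint
action, at the functional $f\partial_t\mapsto f(0)$. The stabilizer of this
functional has finite codimension, and it defines a filtration whose
completion is $W_1$.

The passage from locality to a linearly compact Lie algebra is the idea
behind the classification of finite simple Lie pseudoalgebras by Bakalov,
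D'Andrea and Kac \cite{BDK}. They tensor a pseudoalgebra with a commutative
algebra of coefficients on which a Lie algebra acts by derivations. Locality
and finiteness make the result linearly compact, simplicity controls the
ideals invariant under the derivations, and the theorems of Cartan and
Guillemin identify the outcome. We follow them in this last step, and our earlier steps resemble theirs. In our situation,
however, there is no locality axiom, no algebra of coefficients and no
finiteness assumption. All three have to be extracted from the identity.

Let $L$ be an infinite-dimensional central simple Lie algebra with an
identity. In Section~\ref{sloc} we show that $L\otimes L$ contains
substitutes for the tensors \eqref{locw}. Otherwise one could repeatedly
square the dimension of a subspace of $L$, up to a constant factor, and this
would produce more independent words than an identity allows. The resulting
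locality holds only modulo operators of finite rank and terms in which an
argument has been frozen (Proposition~\ref{ploc}).

In Section~\ref{ssym} we prove that such tensors have a nontrivial common
zero. More precisely, the symmetric algebra of $L$ has a nonzero invariant
ideal whose radical does not contain $L$ (Theorem~\ref{tideal}). This
provides the coefficients: a field $F$ on which $L$ acts by derivations, such
that $F\otimes L$ has a nonzero proper invariant subalgebra. In
Section~\ref{sinv} we observe that an invariant subalgebra $\fp$ acts on
$(F\otimes L)/\fp$ by operators of finite rank. The identity then forces a
maximal one to have finite codimension (Theorem~\ref{tcodim}).

Our main result is Theorem~\ref{tmain}. It states that \emph{a simple Lie
algebra of characteristic $0$ satisfies a polynomial identity if and only if
it is finite dimensional over its centroid or becomes, over an extension of
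the centroid, a dense subalgebra of one of $W_N$, $S_N$, $H_N$, $K_N$.} No
grading, growth condition or finite generation is assumed. For complex Lie
algebras of countable dimension no extension of scalars is needed
(Corollary~\ref{cbig}). In Section~\ref{svar} we list the varieties generated
by simple Lie algebras. We also show that the codimensions of a simple Lie
algebra either equal $(n-1)!$ or grow at most exponentially.

The closest earlier work is that of Razmyslov. He described the simple Lie
algebras satisfying \eqref{stand} with $n=4$ \cite{R1, R3} (see also
\cite{PR, DMS}). He also obtained subalgebras of finite codimension for
simple Lie algebras satisfying all identities of some $W_N$, and more
generally for those whose codimensions grow exponentially \cite{R2, R4}.
Unlike in the associative case, this is a real restriction on the identities,
because already solvable Lie algebras can have superexponential codimension
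growth \cite{P}. Locally finite simple Lie algebras with an identity were
treated by Bahturin and Strade \cite{BS}. To our knowledge, the question was
open even for the standard identities with arbitrary $n$.

Several ingredients are borrowed. The count of words in Lemma~\ref{lwords} is
that of Grishkov and Razmyslov \cite{Gr, R4}, and the use of the graded
algebra of an associative envelope to find subalgebras goes back to Razmyslov
as well. The tensors \eqref{locw} are essentially the differentiators of
Billig and Futorny \cite{BF}. For vector fields on the line, the zeros of
invariant ideals were determined by Petukhov and Sierra \cite{PS}. Other
sources are named where they are used. Apart from textbook facts, the only
result we use without proof is Cartan's Theorem~\ref{tcartan}.

Just as Kaplansky's theorem does not list the division algebras, our theorem
does not list the dense simple subalgebras of $W_N$, $S_N$, $H_N$, $K_N$ up to
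isomorphism. Nor do we treat positive characteristic or superalgebras, where
the argument of Section~\ref{sinv} does not apply.

Throughout the paper $\kk$ is a field of characteristic $0$, and tensor
products and dimensions are over $\kk$ unless another field is indicated.

\section{Preliminaries on Simple Lie Algebras and Identities}\label{sprel}

Here we fix notation and prove four elementary lemmas.

\subsection{Notation and basic facts}\label{subnot}
For a Lie algebra $L$, let $U_n\subset U(L)$ be the span of the products of
at most $n$ elements of $L$, so that $U_0=\kk$, and put $U_{-1}=0$. The
adjoint action of $u\in U(L)$ on $x\in L$ is written $u\cdot x$. Since
$[y,U_n]\subset U_n$ for $y\in L$, we have
\begin{equation}\label{move}
yU_n\subset U_ny+U_n,\qquad U_ny\subset yU_n+U_n .
\end{equation}
For a subspace $Y\subset L$, put $Y^{[l]}=\kk+Y+\dots+Y^l\subset U(L)$. By
\eqref{move}, a product in any order of at most $n$ elements of $L$ and at
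most $l$ elements of $Y$ lies in $U_nY^{[l]}$.

Simple Lie algebras are understood to be nonabelian. The \emph{centroid}
$\Gamma$ of a simple Lie algebra $L$ is the ring of endomorphisms of the
adjoint module, and $L$ is called \emph{central} if $\Gamma=\kk$. Recall from
\cite[Chapter~X]{J} that $\Gamma$ is a field, that $L$ is central simple over
$\Gamma$, and that a central simple Lie algebra remains so under any
extension of scalars. If $L$ is central simple, then by the density theorem
any finite linearly independent family in $L$ can be sent to any prescribed
family by an element of $U(L)$.

\begin{lemma}\label{lbound}
Let $L$ be a simple Lie algebra and $0\ne x\in L$. Then $L=U_n\cdot x$ for
some $n$.
\end{lemma}

\begin{proof}
Write $x$ as a finite sum of commutators $[b,b']$. Since $L=U(L)\cdot x$,
all $b,b'$ lie in $U_q\cdot x$ for some $q$. By the Leibniz rule, $U_n\cdot x$
is contained in the sum of the spaces $[U_i\cdot b,U_j\cdot b']$ with
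$i+j\le n$. One of $i,j$ is at most $n/2$, hence
\[
U_n\cdot x\subset[L,U_{\lfloor n/2\rfloor+q}\cdot x]
\subset U_{\lfloor n/2\rfloor+q+1}\cdot x .
\]
Taking $n=2q+3$, we see that $U_{2q+2}\cdot x$ is an ideal.
\end{proof}

\subsection{Weak identities}
Let $\rho$ be a homomorphism from $L$ to the commutator algebra of an
associative algebra $R$. By a \emph{weak identity} of $\rho$ we mean a
nonzero multilinear associative polynomial $f(X_1,\dots,X_d)$, $d\ge1$, that
vanishes on $\rho(L)$.

We say that $L$ \emph{satisfies an identity} if some nonzero element of a
free Lie algebra vanishes on $L$. After linearization, the identity can be
written as
\begin{equation}\label{ident}
f(\ad x_1,\dots,\ad x_d)\,x_0=0
\end{equation}
with $f\neq0$ multilinear. Thus the adjoint representation has a weak
identity. Renumbering the variables and rescaling, we may assume that
$X_1\cdots X_d$ has coefficient $1$ in $f$. The identity \eqref{ident}
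survives extension of scalars.

\begin{lemma}\label{lstair}
Assume that $\rho\colon L\to R$ is nonzero and has a weak identity. Then
there are $h_1,\dots,h_p\in L$ and a nonzero linear combination $s$ of
nonempty products of the $\rho(h_i)$ such that
$\rho(L)s\subset\sum_i\rho(h_i)R$.
\end{lemma}

\begin{proof}
Take a weak identity $f$ of least degree $d$; then $d\ge2$. Write
$f=\sum_iX_if_i$, where we may assume $f_d\ne0$. By minimality,
$s=f_d(\rho(h_1),\dots,\rho(h_{d-1}))$ is nonzero for some $h_i\in L$. Now
evaluate $f$ at $\rho(h_1),\dots,\rho(h_{d-1}),\rho(y)$ for $y\in L$.
\end{proof}

The next lemma is a linear counterpart of P.~M.~Neumann's theorem on laws in
groups of finitary permutations \cite{N}.

\begin{lemma}\label{lfin}
Let a Lie algebra $\fp$ act on a space $T\neq0$ by operators of finite rank.
If this representation has a weak identity, then $T$ contains a nonzero
finite-dimensional submodule.
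\end{lemma}

\begin{proof}
We may assume that the action is nonzero. Take $s\in\End T$ and $h_i$ as in
Lemma~\ref{lstair}, and let $0\ne v\in sT$. Then $\fp v\subset\sum_ih_iT$ is
finite dimensional. Hence the annihilator of $v$ is a subalgebra of finite
codimension in $\fp$; let $g_1,\dots,g_r$ be a basis of a complement to it.
By the Poincar\'e--Birkhoff--Witt theorem, $U(\fp)v$ is spanned by the
vectors $g_1^{n_1}\cdots g_r^{n_r}v$. These lie in the finite-dimensional
space $\kk v+\sum_ig_iT$.
\end{proof}

\subsection{Reduced words}
Consider words without repeated letters in an ordered alphabet
$x_1<\dots<x_n$. Such a word is \emph{regular} if it is nonempty and begins
with its greatest letter. It is \emph{$d$-reduced} if it has no factor
$v_1\cdots v_d$ in which the $v_i$ are regular and their first letters
decrease. Let $a_d(n)$ be the number of $d$-reduced words containing all $n$
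letters.

We will also allow a finite set $Y$ of auxiliary letters, which may be
repeated. For a word $w$, let $\bar w$ be the result of deleting them. Once
an element of $L$ is assigned to each letter, $w$ defines an operator on $L$,
namely the corresponding product of adjoint operators.

\begin{lemma}[cf.\ \cite{Gr, R4}]\label{lwords}
{\rm(i)} The series $\alpha_d(t)=\sum_{n\ge0}a_d(n)t^n/n!$ converges for all
$t$.

{\rm(ii)} Let $L$ satisfy \eqref{ident}, and let $w$ be a word containing
each $x_i$ exactly once. Then the operator defined by $w$ is a linear
combination of operators defined by rearrangements $w'$ of $w$ for which
$\bar w'$ is $d$-reduced.
\end{lemma}

\begin{proof}
(i) We have $\alpha_1=1$. Let $d\ge2$ and let $ux_nu'$ be $d$-reduced. Then
$u$ is $d$-reduced. Moreover, $u'$ is $(d-1)$-reduced, because $x_n$ followed
by any initial segment of $u'$ can serve as $v_1$. Hence
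$\alpha_d'\le\alpha_d\alpha_{d-1}$ coefficientwise, and $\alpha_d$ is
majorized by $\exp\int_0^t\alpha_{d-1}$. The claim follows by induction on
$d$.

(ii) Order $Y$, place it below $x_1$, and order the rearrangements of $w$
lexicographically. Suppose that $\bar w$ has a forbidden factor
$v_1\cdots v_d$. Then $w$ has a factor $w_1\cdots w_d$ such that
$\bar w_i=v_i$ and $w_i$ begins with the first letter of $v_i$. The
left-normed commutator $[w_i]$ of the letters of $w_i$ equals $w_i$ plus a
combination of rearrangements that begin with a smaller letter. Since the
first letters of the $w_i$ decrease, $f([w_1],\dots,[w_d])$ equals
$w_1\cdots w_d$ plus a combination of smaller rearrangements. This expression
acts on $L$ as zero, and we conclude by induction.
\end{proof}

\section{Linearly Compact Completions}\label{slc}

In this section we recall Cartan's classification and explain how it applies
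to a simple Lie algebra with a subalgebra of finite codimension. This
material is essentially known.

The Lie algebra $W_N$ consists of the vector fields
$\sum_if_i\,\partial/\partial t_i$ with $f_i\in\kk[[t_1,\dots,t_N]]$, and it
carries the formal topology. Its subalgebras $S_N$ ($N\ge2$), $H_N$ ($N$
even) and $K_N$ ($N\geq 3$ odd) consist of the fields that preserve,
respectively, the standard volume form, symplectic form and contact
structure. All of them are \emph{linearly compact}: as topological vector
spaces, they are inverse limits of finite-dimensional discrete spaces. We use
the following theorem in the form given in \cite{G1, G2} and
\cite[Theorem~6.8]{BDK}.

\begin{theorem}[Cartan]\label{tcartan}
Let $\kk$ be algebraically closed. An infinite-dimensional linearly compact
Lie algebra over $\kk$ without nonzero proper closed ideals is topologically
isomorphic to $W_N$,~$S_N$,~$H_N$ or $K_N$ for some $N$.
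\end{theorem}

\begin{proposition}\label{pdense}
Let $\kk$ be algebraically closed, and let $L$ be an infinite-dimensional
simple Lie algebra with a proper subalgebra $L_0$ of finite codimension. Then
$L$ is isomorphic to a dense subalgebra of $W_N$, $S_N$, $H_N$ or $K_N$ for
some $N$.
\end{proposition}

\begin{proof}
Put $L_i=L$ for $i<0$ and $L_{i+1}=\{a\in L_i\mid[a,L]\subset L_i\}$ for
$i\ge0$. The Jacobi identity gives $[L_i,L_j]\subset L_{i+j}$. For $i\geq0$,
the space $L_i/L_{i+1}$ embeds in $\Hom(L/L_0,L_{i-1}/L_i)$, so all $L_i$ have
finite codimension. Therefore $\cL=\varprojlim L/L_i$ is a nonzero linearly
compact Lie algebra, filtered by open subspaces $\cL_i$. The image of
$L=[L,L]$ is dense in it.

Let $I$ be a closed ideal such that $I+\cL_i=\cL$ for some $i\ge1$. Then the
open subspace $I+\cL_{2i}$ contains $[\cL,\cL]$, hence equals $\cL$.
Repeating this, we find that $I$ is dense, so $I=\cL$. Thus a closed ideal is
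proper exactly when its image in the finite-dimensional space $\cL/\cL_1$ is
proper. By Zorn's lemma there is a maximal proper closed ideal $I$. The map
$L\to\cL/I$ has dense image, so it is nonzero and hence injective. It remains
to apply Theorem~\ref{tcartan} to $\cL/I$.
\end{proof}

The $n$th \emph{codimension} $c_n(L)$ is the dimension of the space of
multilinear Lie polynomials in $n$ variables modulo the identities of $L$.

\begin{lemma}\label{lwn}
The Lie algebra $W_N$ satisfies \eqref{stand} for $n>N^2+2N$. Moreover,
$c_n(W_N)\le N(2^{N+1}N)^n$ for all $n$.
\end{lemma}

\begin{proof}
The values of a multilinear Lie polynomial span an ideal, and an ideal whose
elements all vanish at the origin is zero. Give the monomial field
$t^\beta\partial/\partial t_i$ the degree $|\beta|-1$. It follows that a
multilinear polynomial is an identity as soon as it vanishes on all tuples of
monomial fields of total degree $-1$. There are at most $N^n2^{(N+1)n}$ such
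$n$-tuples, and the values on them lie in an $N$-dimensional space. This
gives the bound on $c_n$. If $n>N^2+2N$, then $n$ distinct monomial fields
have total degree at least $1$. Together with $x_0$ they have total degree at
least $0$, which proves \eqref{stand}.
\end{proof}

\section{Locality in Lie Algebras with an Identity}\label{sloc}

In this section $L$ is an infinite-dimensional Lie algebra with zero center
that satisfies \eqref{ident}. We construct analogues of the tensors
\eqref{locw} for $L$.

\subsection{Locality for fixed arguments}
Let $\cM_j$ be the finite set of Lie monomials $w(a,b;y_1,\dots,y_j)$ in
which $a$ and $b$ occur exactly once and each $y_i$ occurs at most once. For
$\om=\sum_ia_i\otimes b_i\in L\otimes L$ and $y\in L^j$, we write
$w(\om;y)=\sum_iw(a_i,b_i;y)$. The same notation will be used for any
expression bilinear in $a,b$.

\begin{lemma}\label{lpoint}
For every $j\ge1$ there is a finite-dimensional subspace $A\subset L$ with
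the following property. For each $y\in L^j$ there is a nonzero symmetric
tensor $\om\in A\otimes A$ such that $w(\om;y)=0$ for all $w\in\cM_j$.
\end{lemma}

\begin{proof}
Assume the contrary, and put $C=2|\cM_j|$. Then for every finite-dimensional
$A$ there is $y\in L^j$ such that $\om\mapsto(w(\om;y))_{w\in\cM_j}$ is
injective on the symmetric tensors in $A\otimes A$. Hence the space
$\sum_ww(A\otimes A;y)$ has dimension at least $(\dim A)^2/C$.

Fix $s\ge1$ and put $n=2^s$. Starting from any subspace $A_0$ of dimension
$q$, we obtain tuples $y^1,\dots,y^s\in L^j$ and subspaces
$A_t=\sum_ww(A_{t-1}\otimes A_{t-1};y^t)$ such that
\begin{equation}\label{lower}
\dim A_s\ge C\,(q/C)^n .
\end{equation}

We now estimate $\dim A_s$ from above, for fixed $s$ and $q\to\infty$. Choose
a basis of $A_0$. The space $A_s$ is spanned by the values of a finite set of
Lie monomials that does not depend on $q$. Each monomial has $n$ places for
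basis elements, and contains the letter $y^t_i$ at most $n/2^t$ times. The
values in which some basis element is repeated span a space of dimension
$O(q^{n-1})$.

Consider the values involving $n$ given distinct basis elements. Apply the
injective map $\ad$, and then Lemma~\ref{lwords}(ii). This shows that their
span has dimension at most $a_d(n)\,b(n)$. Here $b(n)$ is the number of words
in the letters $y^t_i$ and a symbol $*$ that contain $*$ exactly $n$ times
and each $y^t_i$ at most $n/2^t$ times.

To bound $b(n)$, give $*$ the weight $1/4$ and $y^t_i$ the weight
$1/(4j\,2^t)$. Let the weight of a word be the product of the weights of its
letters. The weights of the letters add up to at most $1/2$, so the weights
of all words add up to at most $2$. Each word counted by $b(n)$ has weight at
least
\[
4^{-n}\prod_{t\ge1}(4j\,2^t)^{-jn/2^t}=\kappa^{-n},
\qquad\text{where}\quad\kappa=4(16j)^j .
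\]
Hence $b(n)\le2\kappa^n$, and
\begin{equation}\label{upper}
\dim A_s\le2\kappa^na_d(n)\binom qn+O(q^{n-1}).
\end{equation}
Comparing \eqref{lower} with \eqref{upper} as $q\to\infty$, we get
$a_d(n)/n!\ge(C\kappa)^{-n}$ whenever $n=2^s$. This contradicts
Lemma~\ref{lwords}(i).
\end{proof}

\subsection{Locality modulo operators of finite rank}\label{subr}
The tensor in Lemma~\ref{lpoint} depends on $y$. We remove this dependence by
differentiating at a point of maximal rank. This is a multilinear form of
Amitsur's lemma on locally linearly dependent operators \cite{Am}; compare
also \cite{Dr}.

Denote by $R$ the associative subalgebra generated by $\ad L$ (no unit is
adjoined) in the quotient of $\End L$ by the ideal of operators of finite
rank. Associative polynomials in elements of $L$ will be evaluated in $R$.

\begin{proposition}\label{ploc}
Let $m,l\ge0$ and $c=(c_1,\dots,c_l)\in L^l$. There exist a finite-dimensional
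subspace $A\subset L$, elements $y_1,\dots,y_m\in L$ and a nonzero symmetric
tensor $\om\in A\otimes A$ with the following property.

Let $g(a,b;z_1,\dots,z_m;c_1,\dots,c_l)$ be an associative polynomial in which
every monomial contains each of $a,b,z_1,\dots,z_m$ exactly once and each
$c_i$ at most once. Then for all $z\in L^m$ we have, in $R$,
\begin{equation}\label{loc}
g(\om;z;c)\in\sum_{\emptyset\ne I\subset\{1,\dots,m\}}g(A\otimes A;z^I;c),
\end{equation}
where $z^I$ is obtained from $z$ by replacing $z_i$ with $y_i$ for all
$i\in I$.
\end{proposition}

\begin{proof}
Take $A$ from Lemma~\ref{lpoint} with $j=m+l+1$. For
$v=(v_0,\dots,v_m)\in L^{m+1}$, let $\Phi_v$ be the linear map
$\eta\mapsto(w(\eta;v,c))_{w\in\cM_j}$ on the symmetric tensors in
$A\otimes A$. It is never injective. Let $r$ be its maximal rank, attained at
$v=y=(y_0,\dots,y_m)$.

Choose linearly independent symmetric tensors $\eta_0,\dots,\eta_r$ and
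linear functionals $\lambda_1,\dots,\lambda_r$ on the target of $\Phi_y$ such
that $\det(\lambda_i\Phi_y\eta_k)_{i,k=1}^r\ne0$. Let $\om(v)$ be the
determinant whose first row is $(\eta_0,\dots,\eta_r)$ and whose other rows
are $(\lambda_i\Phi_v\eta_0,\dots,\lambda_i\Phi_v\eta_r)$, $1\le i\le r$. This
is a symmetric tensor in $A\otimes A$ that depends polynomially on $v$, and
$\om:=\om(y)$ is nonzero. For any functional $\lambda$, the scalar
$\lambda\Phi_v\om(v)$ is a minor of $\Phi_v$ of size $r+1$. Hence
$\Phi_v\om(v)=0$ for all $v$.

Let $w$ be the Lie polynomial obtained by evaluating $g$ on adjoint operators
and applying the result to a new variable $z_0$. It is a linear combination
of elements of $\cM_j$, so $w(\om(v);v,c)=0$. Put $v_i=y_i+t_iz_i$ and take
the coefficient of $t_0\cdots t_m$:
\begin{equation}\label{expand}
\sum_{I\subset\{0,\dots,m\}}w(\om_I;(z_0,\dots,z_m)^I,c)=0 .
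\end{equation}
Here $\om_I\in A\otimes A$ is the coefficient of $\prod_{i\in I}t_i$ in
$\om(v)$. It depends multilinearly on the $z_i$ with $i\in I$, it does not
depend on the other $z_i$, and $\om_\emptyset=\om$.

Fix $z_1,\dots,z_m$ and regard each term of \eqref{expand} as a linear
operator applied to $z_0$. If $0\in I$, this operator has finite rank,
because $z_0$ enters only through $\om_I\in A\otimes A$. If $0\notin I$, its
image in $R$ is $g(\om_I;z^I;c)$. This proves \eqref{loc}.
\end{proof}

\section{Invariant Ideals of the Symmetric Algebra}\label{ssym}

In this section $L$ is an infinite-dimensional central simple Lie algebra
that satisfies an identity. It acts by derivations on its symmetric algebra
$\Sym L$, and ideals stable under this action are called \emph{invariant}.
Our aim is the following result.

\begin{theorem}\label{tideal}
There exist a nonzero invariant ideal $\cI\subset\Sym L$ and an element
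$x\in L$ no power of which lies in $\cI$.
\end{theorem}

\subsection{A simple associative envelope}
Let $R$ be the algebra from Section~\ref{subr}. By Lemma~\ref{lfin}, not all
adjoint operators of $L$ have finite rank. Hence the map $L\to R$ is nonzero,
and therefore injective. Any nonzero element of $L$ generates $R$ as an
ideal, so by Zorn's lemma $R$ has a maximal proper ideal. Let $Q$ be the
quotient by it. Then $Q$ has no nonzero proper ideals, it contains $L$, and
it is generated by $L$. Since $L=[L,L]$, we have $Q^2=Q$. The inclusion
$L\to Q$ has a weak identity, and \eqref{loc} holds in $Q$.

Let $\hQ=\kk\oplus Q$ be the algebra obtained by adjoining a unit, and let
$Q_n\subset\hQ$ be the image of $U_n$.

\begin{proposition}\label{pinf}
We have $Q_n\ne\hQ$ for all $n$.
\end{proposition}

The proof relies on a lemma which says that, if the proposition failed,
finitely many elements of $L$ would play the role of a unit in $Q$.

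\begin{lemma}\label{lunit}
If $Q_m=\hQ$ for some $m$, then $Q=E\hQ E$ for some finite-dimensional
subspace $E\subset L$.
\end{lemma}

\begin{proof}
We show by descending induction on $n=m,\dots,0$ that $Q=Q_nE\hQ$ for some
finite-dimensional $E\subset L$. For $n=m$, any $E\neq0$ will do. Assume that
$Q=Q_nE_0\hQ$ with $n\ge1$, and let
\[
I=\{r\in Q\mid Q_nr\subset Q_{n-1}E\hQ
\text{ for some finite-dimensional }E\subset L\}.
\]
This is a right ideal. It is also a left ideal, because
$Q_nyr\subset y\hQ+Q_nr$ for $y\in L$ by \eqref{move}. It contains the nonzero
element $s$ of Lemma~\ref{lstair}, since
\[
Q_ns=Q_{n-1}(\kk+L)s\subset\sum_iQ_{n-1}h_i\hQ .
\]
Hence $I=Q$. In particular $E_0\subset I$, which gives the inductive step.

Thus $Q=E\hQ$. The same argument applies to the opposite algebra, so after
enlarging $E$ we also have $Q=\hQ E$. Then $Q=Q^2=E\hQ E$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pinf}]
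Say that a subspace of $\hQ$ has \emph{order at most $n$} if it lies in
$Q_nD$ for some finite-dimensional $D\subset\hQ$. This property is preserved
by finite sums. By \eqref{move}, it is also preserved by left and right
multiplication by a fixed element of $\hQ$.

Assume that the proposition is false. Then there is a least $m$ such that
$\hQ$ has order at most $m$. We have $m\ge1$ because $\dim L=\infty$. Write
$\hQ=Q_mD$, where $D$ is spanned by finitely many products of elements of $L$
(the empty product is allowed). List all their factors, with repetitions, as
$c_1,\dots,c_l$. Let $\om=\sum_ia_i\otimes b_i$ be the tensor given by
Proposition~\ref{ploc} for these $m$ and $c$. We write it so that the $a_i$
are linearly independent and $b_1\ne0$, and put
\[
\theta(r)=\sum_ia_irb_i,\qquad r\in\hQ .
\]

We claim that $\theta(\hQ)$ has order at most $m-1$. This is clear for
$\theta(Q_{m-1}D)$. If $\delta$ is one of the products spanning $D$, apply
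\eqref{loc} to $g=az_1\cdots z_m\delta b$. Every product on the right-hand
side contains at most $m-1$ of the $z_i$. Its other factors are bounded in
number and lie in a fixed finite-dimensional subspace of $L$. The claim now
follows from \eqref{move}.

Next we use density, as in Martindale's treatment of generalized identities
\cite{Mar}. Let $e,e'\in L$. There are $u,u'\in U(L)$ such that
$u\cdot a_1=e$, $u\cdot a_i=0$ for $i>1$, and $u'\cdot b_1=e'$. Inside $\hQ$,
the actions of $u$ and $u'$ on $L$ have the form
$y\mapsto\sum_\mu p_\mu yq_\mu$ and $y\mapsto\sum_\nu p'_\nu yq'_\nu$, where
the sums are finite. Hence
\[
\sum_{\mu,\nu}p_\mu\,\theta(q_\mu rp'_\nu)\,q'_\nu
=\sum_i(u\cdot a_i)\,r\,(u'\cdot b_i)=ere'
\qquad\text{for all }r\in\hQ .
\]
So $e\hQ e'$ has order at most $m-1$. By Lemma~\ref{lunit}, the same is true
of $\hQ=\kk+E\hQ E$. This contradicts the choice of $m$.
\end{proof}

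\subsection{Construction of an invariant ideal}
Let $B=\bigoplus_{p\ge0}Q_p/Q_{p-1}$. This is a graded commutative algebra
generated by $B_1=L$, and $L$ acts on it by derivations. The multiplication
maps $\pi\colon L^{\otimes p}\to B_p$ commute with this action.

\begin{proof}[Proof of Theorem~\ref{tideal}]
By Proposition~\ref{pinf}, the ideal of $B$ generated by $L$ is not
nilpotent. By Lemma~\ref{lbound}, there is then a least $n\ge0$ such that
$U_n\cdot x$ generates a non-nilpotent ideal of $B$ for some $x\in L$. Fix
these $n$ and $x$.

For a finite-dimensional subspace $E\subset L$, let $J_E$ be the ideal of $B$
generated by $U_{n-1}\cdot E$. By the choice of $n$, it is a finite sum of
nilpotent ideals, hence nilpotent. (It is zero if $n=0$.) By \eqref{move},
\begin{equation}\label{je}
y\cdot J_E\subset J_{E+[y,E]}\qquad\text{for }y\in L .
\end{equation}
Identify $\Sym^pL$ with the symmetric tensors in $L^{\otimes p}$ by
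symmetrization. For $p\ge1$, let $\cI_p$ consist of all $\phi\in\Sym^pL$ for
which there is a finite-dimensional $E\subset L$ such that
\begin{equation}\label{defi}
\pi\bigl((u_1\otimes\dots\otimes u_p)\cdot\phi\bigr)\in J_E
\qquad\text{for all }u_1,\dots,u_p\in U_n .
\end{equation}
We verify that $\cI=\bigoplus_{p\ge1}\cI_p$ has the required properties.

For $z\in L$, the product $\phi z$ is the average of the tensors obtained by
inserting $z$ into $\phi$ in the $p+1$ possible places. Since $B$ is
commutative and $J_E$ is an ideal, $\cI$ is an ideal. For $y\in L$ and
$u=u_1\otimes\dots\otimes u_p$, we have
\[
u\cdot(y\cdot\phi)=y\cdot(u\cdot\phi)
-\sum_i(u_1\otimes\dots\otimes[y,u_i]\otimes\dots\otimes u_p)\cdot\phi .
\]
As $[y,u_i]\in U_n$, it follows from \eqref{je} that $\cI$ is invariant.

Suppose that $x^p\in\cI$. Then \eqref{defi} says that every product of $p$
elements of $U_n\cdot x$ lies in the nilpotent ideal $J_E$. This contradicts
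the choice of $x$.

It remains to show that $\cI\ne0$. Let $A$, $y_1,\dots,y_{2n}$ and $\om$ be
given by Proposition~\ref{ploc} with $m=2n$ and $l=0$. Let $Y$ be the span of
the $y_i$, and put $E=Y^{[n]}\cdot A$. We claim that $\om$ satisfies
\eqref{defi} with this $E$. Since $A\subset E$, this is clear when $u_1$ or
$u_2$ lies in $U_{n-1}$. So let $u_1=z_1\cdots z_n$ and
$u_2=z_{n+1}\cdots z_{2n}$ with $z_i\in L$, and apply \eqref{loc} to
\[
g=[z_1,\dots,[z_n,a]\dots]\;[z_{n+1},\dots,[z_{2n},b]\dots].
\]
Each term on the right-hand side is a sum of products of two elements of $L$.
In at least one of the two, some $z_i$ has been replaced by $y_i$, so by
\eqref{move} this element lies in $U_{n-1}\cdot E$. (For $n=0$ the right-hand
side is zero.) Passing from $Q_2$ to $B_2$, we obtain
$\pi((u_1\otimes u_2)\cdot\om)\in J_E$. Thus $0\ne\om\in\cI_2$.
\end{proof}

\section{Invariant Subalgebras over a Differential Field}\label{sinv}

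In this section $L$ is a central simple Lie algebra. For a field extension
$F$ of $\kk$, we write $L_F$ for the simple Lie algebra $F\otimes L$ over
$F$. Its subspaces and subalgebras, and their dimensions, are understood over
$F$.

\subsection{The field of coefficients}
Assume that $L$ acts on $F$ by $\kk$-linear derivations. For $y\in L$, put
\begin{equation}\label{nabla}
\nabla_y(\alpha\otimes b)=y(\alpha)\otimes b+\alpha\otimes[y,b],
\qquad\alpha\in F,\ b\in L .
\end{equation}
Then $\nabla_y$ is a derivation of the bracket of $L_F$, and
$\nabla_y(\alpha v)=y(\alpha)v+\alpha\nabla_yv$. A subspace of $L_F$ is called
\emph{invariant} if it is stable under all $\nabla_y$.

\begin{proposition}\label{pfield}
Assume that $\Sym L$ has a nonzero invariant ideal $\cI$ that contains no
power of some $x\in L$. Then $L$ acts by derivations on a field $F\supset\kk$
such that $L_F$ has a nonzero proper invariant subalgebra.
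\end{proposition}

\begin{proof}
Choose a prime ideal $P'\supset\cI$ with $x\notin P'$. Let $P$ be the kernel
of the algebra homomorphism
\[
\Sym L\to\Hom\bigl(U(L),(\Sym L)/P'\bigr),\qquad
\phi\mapsto(u\mapsto u\cdot\phi+P'),
\]
where the target has the convolution product. In characteristic $0$, a
Poincar\'e--Birkhoff--Witt basis of divided powers identifies the target with
a ring of formal power series over the domain $(\Sym L)/P'$. Hence $P$ is
prime (cf.\ \cite[3.3.2]{Di}). Clearly $P$ is invariant and
$\cI\subset P\subset P'$.

Let $F$ be the field of fractions of $(\Sym L)/P$, and let
$\psi\colon L_F\to F$ be the $F$-linear extension of the natural map
$L\to F$. Then $\psi(x)\ne0$ and $\psi(\nabla_yv)=y(\psi(v))$. It follows that
the stabilizer
\[
\fh=\{h\in L_F\mid\psi([L_F,h])=0\}
\]
is an invariant subalgebra. It is proper because $L_F=[L_F,L_F]$.

To see that $\fh\ne0$, take a nonzero $\phi\in P$ of least degree, and write
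it as a polynomial in a basis $\{e_i\}$ of $L$. Since $\phi$ is not constant,
some $\partial\phi/\partial e_i$ is nonzero, and so it does not lie in $P$.
Thus $h=\sum_i(\partial\phi/\partial e_i)\otimes e_i$ is a nonzero element of
$L_F$. For $y\in L$, the element $\psi([y,h])$ is the image of
$y\cdot\phi\in P$ in $F$, so it vanishes. Hence $h\in\fh$.
\end{proof}

\subsection{Maximal invariant subalgebras}
An invariant subspace of $L_F$ that contains a nonzero element of
$1\otimes L$ is all of $L_F$. Therefore, by Zorn's lemma, every proper
invariant subalgebra is contained in a maximal one.

\begin{theorem}\label{tcodim}
Let $L$ be a central simple Lie algebra that satisfies an identity and acts
by derivations on a field $F$. Let $\fp\ne0$ be maximal among the proper
invariant subalgebras of $L_F$. Then $\fp$ has finite codimension in $L_F$.
\end{theorem}

\begin{proof}
Consider the $\fp$-module $T=L_F/\fp$. Let
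$h=\sum_i\alpha_i\otimes b_i\in\fp$ and $y\in L$. Since $\nabla_yh\in\fp$,
formula \eqref{nabla} gives
\[
[h,y]\equiv\sum_iy(\alpha_i)\otimes b_i\pmod{\fp}.
\]
So $hT$ lies in the span of the images of the $b_i$. In other words, $\fp$
acts on $T$ by operators of finite rank. This representation has a weak
identity by \eqref{ident}. By Lemma~\ref{lfin}, applied over $F$, the module
$T$ contains a finite-dimensional irreducible submodule $V$.

The normalizer of $\fp$ is an invariant subalgebra. It is proper, because
$L_F$ is simple, so it equals $\fp$. Hence $T$ has no nonzero
$\fp$-invariant vectors, and some $h\in\fp$ acts nontrivially on $V$.

Let $T_1$ be the sum of all finite-dimensional submodules of $T$ whose
composition factors are all isomorphic to $V$. The length of such a submodule
is at most the rank of $h$ on $T$, so $\dim T_1<\infty$. We claim that $T_1$
is stable under the operators induced on $T$ by the $\nabla_y$. Indeed, the
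relations
\[
\nabla_y(\alpha v)=y(\alpha)v+\alpha\nabla_yv,\qquad
\nabla_y(gv)=(\nabla_yg)v+g\nabla_yv\qquad(\alpha\in F,\ g\in\fp)
\]
show that $\nabla_y$ induces an $F$-linear homomorphism of $\fp$-modules
$T_1\to T/T_1$. So $T_1+\nabla_yT_1$ is a finite-dimensional submodule with
all composition factors isomorphic to $V$. It therefore equals $T_1$.

Let $\fp_0=\fp$, let $\fp_1$ be the preimage of $T_1$ in $L_F$, and put
$\fp_{i+1}=\fp_i+[\fp_1,\fp_i]$ for $i\ge1$, as in the Weisfeiler filtration
\cite{W}. The union of the $\fp_i$ is the subalgebra generated by $\fp_1$. It
is invariant and strictly contains $\fp$, so it equals $L_F$. Each $\fp_i$ is
a $\fp$-module. For $G_i=\fp_i/\fp_{i-1}$, the bracket gives surjective
homomorphisms of $\fp$-modules
\[
G_1\otimes_FG_i\to G_{i+1},\qquad i\ge1 .
\]
In particular, all $G_i$ are finite dimensional.

Since $G_1=T_1$ has no trivial composition factors, there are
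$h_1,\dots,h_r\in\fp$ with $G_1=\sum_kh_kG_1$. Each $h_k$ has finite rank on
$T$, so it acts as zero on $G_i$ for all large $i$. For such $i$,
\[
G_{i+1}=\sum_k[h_kG_1,G_i]
\subset\sum_k\bigl(h_kG_{i+1}+[G_1,h_kG_i]\bigr)=0 .
\]
Hence $L_F=\fp_i$ for large $i$, and $\dim T<\infty$.
\end{proof}

\section{Structure of Simple Lie Algebras with an Identity}\label{smain}

We can now prove the result announced in the introduction.

\begin{theorem}\label{tmain}
Let $L$ be a simple Lie algebra over a field of characteristic $0$, and let
$\Gamma$ be its centroid. The following conditions are equivalent{\rm:}

{\rm(a)} $L$ satisfies a polynomial identity{\rm;}

{\rm(b)} $L$ satisfies the standard identity \eqref{stand} for some
$n${\rm;}

{\rm(c)} for some field $F\supset\Gamma$, the Lie algebra $F\otimes_\Gamma L$
has a proper $F$-subalgebra of finite codimension{\rm;}

{\rm(d)} either $\dim_\Gamma L<\infty$, or there is an algebraically closed
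field $F\supset\Gamma$ such that $F\otimes_\Gamma L$ is isomorphic to a dense
subalgebra of one of the Lie algebras $W_N$, $S_N$, $H_N$, $K_N$ over $F$.
\end{theorem}

\begin{proof}
If $\dim_\Gamma L<\infty$, all four conditions hold. Otherwise we regard $L$
as an infinite-dimensional central simple Lie algebra over $\Gamma$.

Assume (a). By Theorem~\ref{tideal} and Proposition~\ref{pfield}, $L$ acts by
derivations on a field $F\supset\Gamma$ such that $F\otimes_\Gamma L$ has a
nonzero proper invariant subalgebra. A maximal proper invariant subalgebra
containing it has finite codimension by Theorem~\ref{tcodim}. This proves
(c).

Assume (c). We may replace $F$ by its algebraic closure. The Lie algebra
$F\otimes_\Gamma L$ is simple, so (d) follows from Proposition~\ref{pdense}.
Finally, (d) implies (b) by Lemma~\ref{lwn}, and (b) is a special case of
(a).
\end{proof}

When the base field is large, the extension of scalars can be avoided.

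\begin{corollary}\label{cbig}
Let $\kk$ be algebraically closed, and let $L$ be an infinite-dimensional
simple Lie algebra whose dimension is less than the cardinality of $\kk$. Then
$L$ satisfies an identity if and only if it is isomorphic to a dense
subalgebra of one of $W_N$, $S_N$, $H_N$, $K_N$ over $\kk$. This applies, in
particular, to all finitely generated infinite-dimensional simple complex Lie
algebras.
\end{corollary}

\begin{proof}
Any proper field extension of $\kk$ has dimension at least $|\kk|$. Indeed,
it contains a transcendental element $t$, and the elements $(t-\alpha)^{-1}$,
$\alpha\in\kk$, are linearly independent. In particular, $\Gamma=\kk$.

Assume that $L$ satisfies an identity, and let $\fp\subset L_F$ be a
subalgebra as in Theorem~\ref{tmain}(c). Choose a finite-dimensional subspace
$E\subset L$ with $L_F=\fp\oplus(F\otimes E)$, and let $\tau$ be the
projection onto the second summand. There is a unital subalgebra
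$\Lambda\subset F$ of dimension at most $\dim L$ such that
$\tau(L)\subset\Lambda\otimes E$. Then
\[
\Lambda\otimes L=\bigl(\fp\cap(\Lambda\otimes L)\bigr)\oplus(\Lambda\otimes E).
\]
The quotient of $\Lambda$ by a maximal ideal is $\kk$. Reducing the above
decomposition modulo such an ideal, we obtain a subalgebra of $L$
complementary to $E\ne0$. Now apply Proposition~\ref{pdense}. The converse
follows from Lemma~\ref{lwn}.
\end{proof}

\section{Application to Varieties of Lie Algebras}\label{svar}

Theorem~\ref{tmain} determines which varieties of Lie algebras are generated
by a simple algebra. Let $\mathcal S$ be the list consisting of the split
finite-dimensional simple Lie algebras over $\kk$ and the Lie algebras $W_N$,
$S_N$, $H_N$, $K_N$ over $\kk$.

\begin{theorem}\label{tvar}
{\rm(i)} A simple Lie algebra over $\kk$ either satisfies no identity or has
the same identities as a member of $\mathcal S$.

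{\rm(ii)} For each $d$, only finitely many members of $\mathcal S$ satisfy an
identity of degree $d+1$. Hence a proper variety of Lie algebras has only
finitely many subvarieties generated by a simple algebra. Moreover, all
simple algebras in it satisfy one and the same standard identity.
\end{theorem}

\begin{proof}
(i) In characteristic $0$, identities are determined by the multilinear ones.
These do not change under extension of scalars or passage to a dense
subalgebra. By Theorem~\ref{tmain}(d), a simple Lie algebra with an identity
has the same identities as a finite-dimensional simple Lie algebra, or as one
of $W_N$, $S_N$, $H_N$, $K_N$, over an algebraically closed field
$F\supset\kk$. Each of these is obtained from a member of $\mathcal S$ by
extension of scalars and completion.

(ii) The Lie algebra $\fsl_{d+2}$ satisfies no identity \eqref{ident}.
Indeed, substitute the matrix units $x_i=e_{i,i+1}$ $(1\le i\le d)$ and
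$x_0=e_{d+1,d+2}$. Only the monomial $X_1\cdots X_d$ contributes, and the
value is $e_{1,d+2}$. On the other hand, a split classical Lie algebra of
rank $r$ contains $\fsl_r$, and each of $W_N$, $S_N$, $H_N$, $K_N$ contains
$\fsl_{\lfloor N/2\rfloor}$. So all but finitely many members of $\mathcal S$
contain $\fsl_{d+2}$. The remaining claims follow from (i) and
Theorem~\ref{tmain}(b).
\end{proof}

\begin{corollary}\label{cgap}
Let $L$ be a simple Lie algebra of characteristic $0$. Then either
$c_n(L)=(n-1)!$ for all $n$, or there is a constant $\gamma$ such that
$c_n(L)\le\gamma^n$ for all $n$.
\end{corollary}

\begin{proof}
The first case occurs when $L$ satisfies no identity. Otherwise we may assume
that $L\in\mathcal S$. If $\dim L=r<\infty$, then $c_n(L)\le r^{n+1}$. If
$L\subset W_N$, we use Lemma~\ref{lwn}.
\end{proof}

\begin{thebibliography}{BDK}

\bibitem[Am]{Am} S.~A.~Amitsur,
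\emph{Generalized polynomial identities and pivotal monomials},
Trans. Amer. Math. Soc. \textbf{114} (1965), 210--226.

\bibitem[Ba]{Ba} Yu.~A.~Bahturin,
\emph{Identical relations in Lie algebras},
VNU Science Press, Utrecht, 1987.

\bibitem[BS]{BS} Yu.~A.~Bahturin and H.~Strade,
\emph{Locally finite-dimensional simple Lie algebras},
Mat. Sb. \textbf{185} (1994), no.~2, 3--32.

\bibitem[BDK]{BDK} B.~Bakalov, A.~D'Andrea and V.~G.~Kac,
\emph{Theory of finite pseudoalgebras},
Adv. Math. \textbf{162} (2001), 1--140.

\bibitem[BF]{BF} Y.~Billig and V.~Futorny,
\emph{Classification of irreducible representations of Lie algebra of vector
fields on a torus}, J. Reine Angew. Math. \textbf{720} (2016), 199--216.

\bibitem[Di]{Di} J.~Dixmier,
\emph{Enveloping algebras}, Grad. Stud. Math. 11, Amer. Math. Soc., 1996.

\bibitem[DMS]{DMS} V.~Dotsenko, F.~Mashurov and B.~Sartayev,
\emph{Invariant operations on vector fields on the line are Lie polynomials},
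arXiv:2611.11900.

\bibitem[Dr]{Dr} J.~Draisma,
\emph{Topological Noetherianity of polynomial functors},
J. Amer. Math. Soc. \textbf{32} (2019), 691--707.

\bibitem[Gr]{Gr} A.~N.~Grishkov,
\emph{On the growth of varieties of Lie algebras},
Mat. Zametki \textbf{44} (1988), 51--54.

\bibitem[G1]{G1} V.~Guillemin,
\emph{A Jordan--H\"older decomposition for a certain class of infinite
dimensional Lie algebras}, J. Differential Geom. \textbf{2} (1968), 313--345.

\bibitem[G2]{G2} V.~Guillemin,
\emph{Infinite dimensional primitive Lie algebras},
J. Differential Geom. \textbf{4} (1970), 257--282.

\bibitem[J]{J} N.~Jacobson,
\emph{Lie algebras}, Interscience, New York, 1962.

\bibitem[Ka]{Ka} I.~Kaplansky,
\emph{Rings with a polynomial identity},
Bull. Amer. Math. Soc. \textbf{54} (1948), 575--580.

\bibitem[Mar]{Mar} W.~S.~Martindale III,
\emph{Prime rings satisfying a generalized polynomial identity},
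J. Algebra \textbf{12} (1969), 576--584.

\bibitem[N]{N} P.~M.~Neumann,
\emph{The lawlessness of groups of finitary permutations},
Arch. Math. \textbf{26} (1975), 561--566.

\bibitem[P]{P} V.~M.~Petrogradsky,
\emph{Growth of polynilpotent varieties of Lie algebras and rapidly growing
entire functions}, Sb. Math. \textbf{188} (1997), 913--931.

\bibitem[PS]{PS} A.~V.~Petukhov and S.~J.~Sierra,
\emph{The Poisson spectrum of the symmetric algebra of the Virasoro algebra},
Compos. Math. \textbf{159} (2023), 933--984.

\bibitem[PR]{PR} G.~Pogudin and Yu.~P.~Razmyslov,
\emph{Prime Lie algebras satisfying the standard Lie identity of degree 5},
J. Algebra \textbf{468} (2016), 182--192.

\bibitem[R1]{R1} Yu.~P.~Razmyslov,
\emph{Simple Lie algebras satisfying the standard Lie identity of degree 5},
Math. USSR-Izv. \textbf{26} (1986), 553--590.

\bibitem[R2]{R2} Yu.~P.~Razmyslov,
\emph{Simple Lie algebras in varieties generated by Lie algebras of Cartan
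type}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{51} (1987), 1228--1264.

\bibitem[R3]{R3} Yu.~P.~Razmyslov,
\emph{Finitely generated simple Lie algebras that satisfy the standard Lie
identity of degree 5}, Vestnik Moskov. Univ. Ser.~1 Mat. Mekh. (1990), no.~3,
37--41.

\bibitem[R4]{R4} Yu.~P.~Razmyslov,
\emph{Identities of algebras and their representations},
Transl. Math. Monogr. 138, Amer. Math. Soc., 1994.

\bibitem[W]{W} B.~Yu.~Weisfeiler,
\emph{Infinite-dimensional filtered Lie algebras and their connection with
graded Lie algebras}, Funct. Anal. Appl. \textbf{2} (1968), 88--89.

\end{thebibliography}

\end{document}
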